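\documentclass[10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{subsection}

\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fX}{\mathfrak{X}}
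\newcommand{\IC}{\mathrm{IC}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\im}{im}

\begin{document}
\title{The local weight-monodromy conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the local weight-monodromy conjecture over $p$-adic fields:
the $\ell$-adic nearby cycles of every admissible formal scheme with smooth generic fiber are monodromy-pure.
Hansen and Zavyalov proved this when the generic fiber has \'etale coordinates locally on the model.
We remove this hypothesis by showing that every smooth affine variety in characteristic zero has a smooth finite cover with stably trivial tangent bundle.
We deduce Gabber's purity theorem for schemes of mixed characteristic with smooth generic fiber.
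For an isolated singularity of mixed characteristic, we show that the intersection form on the exceptional fiber of any resolution is nondegenerate.
\end{abstract}

\maketitle

\section{Introduction}

One aim of the work of Hansen and Zavyalov \cite{HZ} is to carry the theory of weights for nearby cycles from equal characteristic to mixed characteristic.
Let $\cX$ be a scheme of finite type over the ring of integers of a local field, and assume that its generic fiber is smooth of pure dimension $d$.
The perverse sheaf $R\Psi_{\cX}\Ql[d]$ has a filtration defined by the monodromy operator and a filtration defined by Frobenius weights.
In equal characteristic, a theorem of Gabber \cite[Theorem 5.1.2]{BB} says that they agree up to a shift by $d$, however singular the special fiber is.
One says that $R\Psi_{\cX}\Ql$ is \emph{monodromy-pure} of weight $0$.

\

The \emph{local weight-monodromy conjecture} \cite[Conjecture 1.4.2]{HZ} predicts the same over a finite extension $K$ of $\Q_p$, for every admissible formal $\cO_K$-scheme $\fX$ with smooth generic fiber $\fX_\eta$.
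For semistable schemes, it follows from the computation of nearby cycles in \cite{RZ} and \cite{Saito}.
Using perfectoid spaces, Hansen and Zavyalov proved it under the following condition:
\begin{itemize}
\item[$(*)$] Every point of $\fX$ has an \'etale neighborhood $\fU$ such that $\fU_\eta$ admits an \'etale morphism to a closed polydisc.
\end{itemize}

\

The condition $(*)$ is a real restriction.
It forces the tangent bundle of $\fX_\eta$ to be trivial on every Milnor fiber, and this already fails for surfaces, see Example \ref{wahl}.
The conjecture is known for a cofinal family of models of a given $\fX_\eta$ by \cite[Corollary 1.4.5]{HZ}.
To return from such a model to $\fX$, one has to push forward along a blow-up.
However, the stability of monodromy-purity under projective pushforward would also imply the global weight-monodromy conjecture, see \cite[Question 1.4.9]{HZ}.

\

In this paper, we prove the local conjecture in general by using finite covers in place of blow-ups.
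Pushforward along a finite morphism is exact on perverse sheaves, so it does preserve monodromy-purity.
Our results are the following.
\begin{itemize}
\item Every smooth affine variety over a field of characteristic zero admits a finite surjective morphism from a smooth variety with stably trivial tangent bundle.
This is Theorem \ref{cover}, and its proof occupies \S \ref{sec:cover}.
\item For every admissible formal $\cO_K$-scheme $\fX$ with smooth generic fiber, $R\Psi_{\fX}\Ql$ is monodromy-pure of weight $0$.
This is Theorem \ref{main}, proven in \S \ref{sec:purity}.
\item Let $\cX$ be a flat $\cO_K$-scheme with smooth generic fiber.
Then $\IC_{\cX}$ is pure along the special fiber, and it splits off from the direct image of $\IC_{\cY}$ for every modification $\cY\to \cX$ centered in the special fiber, after passing to the maximal unramified extension.
We also obtain the expected weight bounds for the link of an isolated singularity.
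See \S \ref{sec:consequences}.
\end{itemize}

\

The covers are built in two steps.
We first write a trivial bundle as the sum of the tangent bundle and a complement, and we split both summands into line bundles on a finite cover.
We then use cyclic covers.
A cyclic cover of degree $m$ inside a line bundle $L$ changes the class of the tangent bundle by $[L]-[L^{m}]$.
These classes can only be added, but the symmetry among the summands of a trivial bundle allows us to realize their negatives too.
This is enough to cancel the whole tangent bundle.
The product of the resulting cover with a polydisc then has \'etale coordinates, and we apply the theorem of Hansen and Zavyalov to it.
Their theorem is the only input from perfectoid geometry.

\

Several ingredients are classical.
Finite covers are used to simplify bundles by Bloch and Gieseker \cite{BG}, and smooth finite multisections are cut out by hypersurfaces of large degree by Kresch and Vistoli \cite{KV}.
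The classes $[L]-[L^{m}]$, together with the power map $L\to L^{m}$, come from Adams's proof of his conjecture for line bundles \cite{Adams}.
The passage from a trivial normal bundle to \'etale coordinates is a form of Kiehl's tubular neighborhood theorem \cite{Kiehl}.

\

We do not prove the global weight-monodromy conjecture for smooth proper varieties.
It was proven by Deligne \cite{WeilII} over function fields, by Scholze \cite{Scholze} for complete intersections in toric varieties, and by Wear \cite{Wear} for complete intersections in abelian varieties.
Our covering theorem has no projective analogue, see Remark \ref{projective}.

\subsection*{Notation and conventions}
We fix distinct primes $p$ and $\ell$.
Schemes over a field or over $\cO_K$ are separated and of finite type, except for strict henselizations and schemes obtained from them.
A formal $\cO_K$-scheme is admissible if it is flat and topologically of finite type.
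We follow \cite{BBD} for perverse sheaves and weights, and we use these symbols.

\

\begin{tabular}{l|l}
$K$ & a finite extension of $\Q_p$ with residue field $\F_q$
\\
$G_K$, $I_K$ & the absolute Galois group of $K$ and its inertia subgroup
\\
$\cX_K$, $\cX_s$ & the generic and special fibers of an $\cO_K$-scheme $\cX$
\\
$\widehat{\cX}$ & the $p$-adic completion of $\cX$
\\
$\fX_\eta$ & the rigid generic fiber of a formal $\cO_K$-scheme $\fX$
\\
$\D^n$ & the closed unit polydisc of dimension $n$ over $K$
\\
$T_X$ & the tangent bundle of a smooth scheme $X$ over a field
\\
$K_0(X)$ & the Grothendieck ring of vector bundles on $X$
\\
$\P(E)$ & the bundle of lines in a vector bundle $E$
\end{tabular}

\section{Construction of finite covers}
\label{sec:cover}

In \S \ref{two}, we construct two kinds of finite covers and compute their tangent bundles.
In \S \ref{laurent}, we prove a lemma on Laurent polynomials.
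We combine these in \S \ref{cancel}.

In the whole section, $k$ is a field of characteristic zero, and $X$ is a nonempty smooth affine $k$-scheme of pure dimension $d$.

\subsection{Cyclic covers and splitting covers}
\label{two}

\begin{df}
A \emph{cover} of $X$ is a finite surjective morphism $f\colon Y\to X$ such that $Y$ is smooth of pure dimension $d$ over $k$.
We set
\[
\tau(f):=[T_Y]-f^*[T_X]\in K_0(Y).
\]
\end{df}

A cover is flat, since it is a finite morphism between smooth schemes of the same pure dimension.
Its source is again affine.
If $g\colon Z\to Y$ is a second cover, then $fg$ is a cover, and
\begin{equation}
\label{additive}
\tau(fg)=g^*\tau(f)+\tau(g).
\end{equation}

We use Bertini's theorem in the following form.
Let $F$ be a vector bundle on a smooth $k$-scheme $P$, generated by a finite dimensional space $W$ of sections.
Then the sections in a dense open subset of $W$ are transverse to the zero section.
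Indeed, the universal zero scheme in $P\times W$ is a vector bundle over $P$, and generic smoothness applies to its projection to $W$.

\begin{lem}
\label{cyclic}
Let $L$ be a line bundle on $X$, and let $m\geq 1$ be an integer.
Then there exists a cover $f\colon Y\to X$ such that
\[
\tau(f)=f^*([L]-[L^{m}]).
\]
\end{lem}
\begin{proof}
Since $X$ is affine, $L^{m}$ is globally generated.
Choose a section $s$ of $L^{m}$ transverse to the zero section.
Let $Y$ be the divisor $v^m=s$ in the total space of $L$, where $v$ is the tautological section.
It is finite and surjective over $X$.
The differential of $v^m-s$ is nonzero at every point of $Y$: use $mv^{m-1}$ where $v\neq 0$, and use $ds$ where $v=0$.
Hence $Y$ is smooth of pure dimension $d$.
The tangent bundle of the total space has class $[T_X]+[L]$, and the normal bundle of $Y$ is $f^*L^{m}$.
This gives the formula.
\end{proof}

\begin{lem}
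\label{codim}
Let $r\geq 2$ and $e\geq 1$ be integers.
Over an algebraically closed field, consider the tuples $(g_1,\ldots,g_{r-1})$ of forms of degree $e$ on $\P^{r-1}$.
Those with infinitely many common zeros form a closed subset of codimension at least $e+1$.
\end{lem}
\begin{proof}
The subset is closed by semicontinuity of fiber dimension.
For a tuple in it, let $j$ be the least index such that the zero set of $g_1,\ldots,g_j$ has dimension greater than $r-1-j$.
Then the zero set of $g_1,\ldots,g_{j-1}$ has pure dimension $r-j\geq 1$, and $g_j$ vanishes on one of its irreducible components.
Any $e+1$ distinct points impose independent conditions on forms of degree $e$.
Hence, when $j$ and $g_1,\ldots,g_{j-1}$ are fixed, $g_j$ lies in a finite union of linear subspaces of codimension at least $e+1$.
\end{proof}

\begin{lem}
\label{split}
Let $E$ be a vector bundle of rank $r$ on $X$.
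Then there exist a cover $f\colon Y\to X$ and line bundles $L_1,\ldots,L_r$ on $Y$ with the following properties.
\begin{enumerate}
\item[\textup{(1)}] $f^*E\simeq L_1\oplus \cdots \oplus L_r$.
\item[\textup{(2)}] $\tau(f)$ lies in the subring of $K_0(Y)$ generated by $[L_1]^{\pm 1},\ldots,[L_r]^{\pm 1}$.
\end{enumerate}
\end{lem}
\begin{proof}
We use induction on $r$.
For $r\leq 1$, take the identity.
Assume $r\geq 2$, and fix an integer $e\geq \max(d,1)$.
Choose a finite dimensional space $V$ of sections generating $\Sym^e(E^\vee)$.
It also generates $\cO(e)$ on $\P(E)$.

Let $B\subset X\times V^{r-1}$ be the set of pairs $(x,g)$ such that $g$ has infinitely many zeros on the geometric fiber of $\P(E)$ over $x$.
The space $V$ surjects onto the forms of degree $e$ on each fiber, so Lemma \ref{codim} gives
\[
\dim B\leq d+\dim V^{r-1}-(e+1)<\dim V^{r-1}.
\]
Hence we can choose a $k$-point $g$ of $V^{r-1}$ that is outside the image of $B$ and transverse to the zero section of $\cO(e)^{\oplus(r-1)}$.
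Let $X'\subset \P(E)$ be its zero scheme.
The projection $h\colon X'\to X$ is proper with finite fibers.
It is surjective because $r-1$ hypersurfaces in $\P^{r-1}$ always meet.
Thus $h$ is a cover.

We set $L:=\cO(-1)|_{X'}$.
The Euler sequence and the normal bundle sequence yield
\begin{equation}
\label{euler}
\tau(h)=[h^*E]\cdot [L]^{-1}-1-(r-1)[L]^{-e}.
\end{equation}
Since $X'$ is affine, we have $h^*E\simeq L\oplus E'$ with $E'$ of rank $r-1$.
Let $h'\colon Y\to X'$ be a cover given by the induction hypothesis for $E'$.
Then $f:=hh'$ satisfies (1) with $L_1:=h'^*L$, and it satisfies (2) by \eqref{additive} and \eqref{euler}.
\end{proof}

\subsection{A lemma on Laurent polynomials}
\label{laurent}

Throughout this subsection, $R$ is a commutative ring with elements $u_1,\ldots,u_n$ such that
\begin{equation}
\label{roots}
(z-u_1)\cdots (z-u_n)=(z-1)^n
\end{equation}
in $R[z]$.
In particular, $u_1\cdots u_n=1$.
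We set $\Lambda:=\Z[t_1^{\pm 1},\ldots,t_n^{\pm 1}]$.
Let $\ev\colon \Lambda\to R$ be the ring homomorphism sending $t_i$ to $u_i$, and let $J\subset \Lambda$ be the ideal $(t_1-1,\ldots,t_n-1)$.

\begin{lem}
\label{positive}
Every element of $\ev(J)$ can be written as a finite sum
\[
(\mu_1-\mu_1^{m_1})+\cdots+(\mu_b-\mu_b^{m_b}),
\]
where each $\mu_a$ is a monomial in $u_1^{\pm 1},\ldots,u_n^{\pm 1}$ with coefficient $1$ and each $m_a$ is a positive integer.
\end{lem}
\begin{proof}
For $m\geq 1$, let $\psi^m$ be the ring endomorphism of $\Lambda$ sending $t_i$ to $t_i^m$.

(I) \emph{Sums with signs.}
We have $\psi^m(t_i-1)\equiv m(t_i-1)$ modulo $J^2$.
Hence $\psi^m$ acts on $J^c/J^{c+1}$ as multiplication by $m^c$.
For fixed $c\geq 1$, the integers $1-m^c$ have no common prime factor, since a prime $m$ does not divide $1-m^c$.
It follows that
\[
J^c=\sum_{m\geq 1}(1-\psi^m)(J^c)+J^{c+1}.
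\]
Substituting $z=u_i$ in \eqref{roots} gives $(u_i-1)^n=0$, so $\ev(J^c)=0$ for large $c$.
Hence every $x\in \ev(J)$ has an expression
\begin{equation}
\label{expression}
x=\sum_{m}\ev(P_m-\psi^m P_m)
\end{equation}
with finitely many $P_m\in \Lambda$.

(II) \emph{Removing the signs.}
The ring of symmetric Laurent polynomials is generated by the elementary symmetric polynomials and $(t_1\cdots t_n)^{-1}$.
By \eqref{roots}, we have $\ev(Q)=Q(1,\ldots,1)$ for these generators, and hence for every symmetric $Q$.
Since $\psi^mQ$ is symmetric too, we obtain $\ev(Q-\psi^m Q)=0$.
Thus \eqref{expression} remains valid if we add any symmetric Laurent polynomial to $P_m$.
Adding large multiples of the orbit sums of the monomials of $P_m$, we arrange that all coefficients of $P_m$ are nonnegative.
Now expand \eqref{expression} in monomials.
\end{proof}

\subsection{Cancelling the tangent bundle}
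\label{cancel}

\begin{thm}
\label{cover}
There exists a cover $Z\to X$ such that $T_Z$ is stably trivial.
\end{thm}
\begin{proof}
Since $X$ is affine, there is a vector bundle $E$ with $T_X\oplus E\simeq \cO_X^{n}$ for some $n\geq 1$.
Apply Lemma \ref{split} to $T_X$ and then to the pullback of $E$.
We obtain a cover $f\colon Y\to X$ and line bundles $L_1,\ldots,L_n$ on $Y$ such that
\[
f^*T_X\simeq L_1\oplus \cdots \oplus L_d,
\quad
L_1\oplus \cdots \oplus L_n\simeq \cO_Y^n.
\]
Taking exterior powers in the second isomorphism, we see that the elements $u_i:=[L_i]$ of $R:=K_0(Y)$ satisfy \eqref{roots}.

By \eqref{additive} and Lemma \ref{split}(2), the class $[T_Y]=f^*[T_X]+\tau(f)$ lies in $\ev(\Lambda)$.
The rank of $\ev(P)$ is $P(1,\ldots,1)$, so $d-[T_Y]$ lies in $\ev(J)$.
Lemma \ref{positive} provides line bundles $M_1,\ldots,M_b$ on $Y$ and positive integers $m_1,\ldots,m_b$ such that
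\[
d-[T_Y]=\sum_{a=1}^b \big([M_a]-[M_a^{m_a}]\big).
\]
Apply Lemma \ref{cyclic} successively to the pullbacks of $M_1,\ldots,M_b$, and let $g\colon Z\to Y$ be the composite cover.
By \eqref{additive}, we have $\tau(g)=g^*(d-[T_Y])$.
This means $[T_Z]=d$ in $K_0(Z)$.
As $Z$ is affine, $T_Z$ is stably trivial.
\end{proof}

\begin{exm}
If $X$ is a curve, then a class in $K_0(X)$ is determined by its rank and determinant.
In this case, the double cover of Lemma \ref{cyclic} with $L=T_X$ already has trivial tangent bundle.
\end{exm}

\begin{rmk}
\label{projective}
Theorem \ref{cover} fails for a projective curve of genus at least $2$, since all its finite covers have genus at least $2$.
The main use of affineness above is that Lemma \ref{cyclic} applies to every line bundle, with no positivity condition.
\end{rmk}

\section{Monodromy-purity}
\label{sec:purity}

We recall nearby cycles and the theorem of Hansen and Zavyalov in \S \ref{review}.
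In \S \ref{coordinates}, we treat generic fibers with stably trivial tangent bundle.
The general case follows in \S \ref{proof}.

\subsection{Review of nearby cycles}
\label{review}

For an $\F_q$-scheme $S$, a \emph{Galois complex} on $S$ means an object of the category $D_c^b(S\times_s \eta;\Ql)$ of \cite{HZ}.
It is a constructible complex on $S_{\ol{\F}_q}$ with a compatible continuous action of $G_K$.
Its weights are defined using a continuous section of $G_K\to \mathrm{Gal}(\ol{\F}_q/\F_q)$, and they do not depend on the section \cite[Theorem 1.1.1]{HZ}.

A perverse Galois complex $\cP$ has a nilpotent monodromy operator $N\colon \cP\to \cP(-1)$ by \cite[Theorem 1.1.3]{HZ}.
Omitting Tate twists, its monodromy filtration is
\begin{equation}
\label{filtration}
M_b\cP:=\sum_{\substack{r,r'\geq 0\\ r-r'=b}}\ker(N^{r+1})\cap \im(N^{r'}).
\end{equation}

\begin{df}
A Galois complex $\cF$ is \emph{monodromy-pure of weight $w$} if $\gr_b^M({}^pH^a(\cF))$ is pure of weight $w+a+b$ for all integers $a$ and $b$.
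This condition is Zariski local on $S$.
\end{df}

\begin{lem}
\label{permanence}
Let $S$ be an $\F_q$-scheme, and let $\cF$ and $\cG$ be Galois complexes on $S$.
\begin{enumerate}
\item[\textup{(1)}]
$\cF\oplus \cG$ is monodromy-pure of weight $w$ if and only if $\cF$ and $\cG$ are.
\item[\textup{(2)}]
If $h\colon S\to S'$ is finite and $\cF$ is monodromy-pure of weight $w$, then so is $h_*\cF$.
\item[\textup{(3)}]
Let $\pi\colon S\times \A^c\to S$ be the projection.
If $\pi^*\cF$ is monodromy-pure of weight $w$, then so is $\cF$.
\end{enumerate}
\end{lem}
\begin{proof}
The filtration \eqref{filtration} is compatible with direct sums and with exact functors that commute with $N$.
This gives (1).
It also gives (2), since $h_*$ is perverse $t$-exact and preserves purity \cite[4.1.3, 5.1.14]{BBD}.

For (3), we set $\cP:=\gr_b^M({}^pH^a(\cF))$.
Since $\pi^*[c]$ is perverse $t$-exact, we have
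\[
\pi^*\cP[c]\simeq \gr_b^M({}^pH^{a+c}(\pi^*\cF)).
\]
Hence $\pi^*\cP$ and $\pi^!\cP\simeq \pi^*\cP(c)[2c]$ are pure of weight $w+a+b$.
If $\sigma$ is the zero section, then $\cP\simeq \sigma^*\pi^*\cP$ has weights $\leq w+a+b$, and $\cP\simeq \sigma^!\pi^!\cP$ has weights $\geq w+a+b$.
\end{proof}

For an $\cO_K$-scheme $\cX$, the functor $R\Psi_{\cX}$ sends constructible complexes on $\cX_K$ to Galois complexes on $\cX_s$.
It commutes with proper pushforward and smooth pullback \cite[Expos\'e XIII, 2.1.7]{SGA7}, and it is perverse $t$-exact \cite[\S 4]{Illusie}.
There is a similar functor for formal schemes, and we have a comparison isomorphism
\begin{equation}
\label{comparison}
R\Psi_{\cX}\Ql\simeq R\Psi_{\widehat{\cX}}\Ql
\end{equation}
by \cite[Theorem 3.5.13]{Huber}.
See the appendices of \cite{HZ} for this formalism with $\Ql$-coefficients.

\begin{thm}[{Hansen--Zavyalov \cite[Theorem 1.4.3]{HZ}}]
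\label{HZ}
Let $\fX$ be an admissible formal $\cO_K$-scheme with smooth generic fiber.
Assume that for every point $x$ of $\fX$ there are a pointed \'etale morphism $(\fU,u)\to (\fX,x)$ and an \'etale morphism $\fU_\eta\to \D^n$ for some $n$.
Then $R\Psi_{\fX}\Ql$ is monodromy-pure of weight $0$.
\end{thm}

\begin{exm}
\label{wahl}
Assume that $p$ is odd, and let $\varpi$ be a uniformizer of $K$.
Let $\cX$ be the quotient of
\[
\cX':=\Spec \big(\cO_K[x,y,z]/(xy-z^2-\varpi)\big)
\]
by the involution $(x,y,z)\mapsto (-x,-y,-z)$.
The action on $\cX_K'$ is free, so $\cX_K$ is smooth.
We claim that the hypothesis of Theorem \ref{HZ} fails for $\widehat{\cX}$ at the image of the origin of $\cX_s'$.

Indeed, the residue of $dx\wedge dy\wedge dz/(xy-z^2-\varpi)$ is an anti-invariant volume form on $\cX_K'$.
An \'etale morphism $\fU_\eta\to \D^2$ would give an invariant volume form on the double cover of $\fU_\eta$, and the ratio of the two would be an anti-invariant unit.
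The special fiber $\cX_s'$ is normal, so $\varpi$ is a prime element in the local ring of the double cover of $\fU$ at the point over $u$.
After multiplication by a power of $\varpi$, the ratio becomes a unit in this local ring.
This is impossible because the involution acts trivially on its residue field.
\end{exm}

\subsection{\'Etale coordinates}
\label{coordinates}

Throughout this subsection, $\cZ=\Spec(B)$ is a flat affine $\cO_K$-scheme.
We assume that $Z:=\cZ_K$ is smooth of pure dimension $d$ and that $T_Z$ is stably trivial.

\begin{lem}
\label{tube}
For some integer $c\geq 0$, there exists an \'etale morphism
\[
\widehat{\cZ}_\eta\times \D^c\to \D^{d+c}.
\]
\end{lem}
\begin{proof}
Choose a closed immersion $\iota\colon \cZ\to \A_{\cO_K}^{d+c}$.
The normal bundle of $Z$ is stably trivial since $T_Z$ is so.
Appending zero coordinates to $\iota$ adds trivial summands to the normal bundle, so we may assume that it is trivial.
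Lift a basis of it to vectors $v_1,\ldots,v_c\in B[1/p]^{d+c}$.
After multiplying by a power of $p$, we have $v_1,\ldots,v_c\in B^{d+c}$.
Consider
\[
\Phi\colon \cZ\times \A^c\to \A_{\cO_K}^{d+c},
\quad
\Phi(z,t):=\iota(z)+t_1v_1(z)+\cdots+t_cv_c(z).
\]

On the generic fiber, $d\Phi$ is a homomorphism $T_Z\oplus \cO^c\to \cO^{d+c}$ depending polynomially on $t$, and it is an isomorphism at $t=0$.
We set
\[
\delta:=\det\big(d\Phi\circ (d\Phi|_{t=0})^{-1}\big)\in B[1/p][t_1,\ldots,t_c].
\]
Then $\delta(z,0)=1$, and $\Phi_K$ is \'etale where $\delta$ is invertible.
For a large integer $e$, we have $\delta(z,p^et)\in 1+pB[t_1,\ldots,t_c]$.
This element is a unit in the $p$-adic completion of $B[t_1,\ldots,t_c]$.
Hence the $\cO_K$-morphism $(z,t)\mapsto \Phi(z,p^et)$ induces an \'etale morphism of rigid generic fibers.
\end{proof}

\begin{prop}
\label{stable}
The complex $R\Psi_{\cZ}\Ql$ is monodromy-pure of weight $0$.
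\end{prop}
\begin{proof}
By Lemma \ref{tube}, the completion of $\cZ\times \A^c$ satisfies the hypothesis of Theorem \ref{HZ}.
Using \eqref{comparison}, we see that $R\Psi_{\cZ\times \A^c}\Ql$ is monodromy-pure of weight $0$.
This complex is the pullback of $R\Psi_{\cZ}\Ql$ to $\cZ_s\times \A^c$, so Lemma \ref{permanence}(3) applies.
\end{proof}

\subsection{Proof of the conjecture}
\label{proof}

\begin{thm}
\label{algebraic}
Let $\cX$ be an $\cO_K$-scheme, and let $f\colon Y\to \cX_K$ be a finite morphism with $Y$ smooth over $K$.
Then $R\Psi_{\cX}(f_*\Ql)$ is monodromy-pure of weight $0$.
In particular, this holds for $R\Psi_{\cX}\Ql$ if $\cX_K$ is smooth.
\end{thm}
\begin{proof}
We may assume that $\cX=\Spec(A)$ is affine.
By Lemma \ref{permanence}(1), we may also assume that $Y$ is nonempty and connected.
Theorem \ref{cover} gives a cover $g\colon Z\to Y$ with $T_Z$ stably trivial.

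The ring $\cO(Z)$ is a finite $A[1/p]$-module.
Choose finitely many generators, and multiply them by a power of $p$ so that they become integral over $A$.
Let $B\subset \cO(Z)$ be the $A$-subalgebra that they generate.
Then $\cZ:=\Spec(B)$ is flat over $\cO_K$ with generic fiber $Z$, and the morphism $h\colon \cZ\to \cX$ is finite.
By Proposition \ref{stable} and Lemma \ref{permanence}(2), the complex
\[
R\Psi_{\cX}(f_*g_*\Ql)\simeq h_{s*}R\Psi_{\cZ}\Ql
\]
is monodromy-pure of weight $0$.

Since $g$ is finite and flat, there is a trace map $g_*\Ql\to \Ql$ whose composite with the unit $\Ql\to g_*\Ql$ is multiplication by $\deg(g)>0$.
Hence $R\Psi_{\cX}(f_*\Ql)$ is a direct summand of the above Galois complex, and Lemma \ref{permanence}(1) gives the result.
\end{proof}

\begin{thm}
\label{main}
Let $\fX$ be an admissible formal $\cO_K$-scheme with smooth generic fiber.
Then $R\Psi_{\fX}\Ql$ is monodromy-pure of weight $0$.
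\end{thm}
\begin{proof}
We may assume that $\fX$ is affine.
By Elkik's algebraization theorem \cite[Th\'eor\`eme 7]{Elkik}, an affine admissible formal $\cO_K$-scheme with smooth generic fiber is the completion of an affine $\cO_K$-scheme of finite type with smooth generic fiber.
Now use \eqref{comparison} and Theorem \ref{algebraic}.
\end{proof}

\begin{rmk}
Theorem \ref{algebraic} passes to direct summands of $f_*\Ql$.
Hence it also covers local systems with finite arithmetic monodromy on a smooth generic fiber, and the constant sheaf on a quotient of a smooth quasi-projective variety by a finite group.
\end{rmk}

\section{Consequences of monodromy-purity}
\label{sec:consequences}

In equal characteristic, monodromy-purity is deduced from Gabber's purity theorem for intermediate extensions \cite[5.3.2]{BBD}.
In \S \ref{intersection}, we run this implication backwards in mixed characteristic.
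We apply the result to isolated singularities in \S \ref{isolated}.

In the whole section, $\cX$ is a flat $\cO_K$-scheme whose generic fiber is smooth of pure dimension $d$, and we set $n:=d+1$.
Let $i\colon \cX_s\to \cX$ and $j\colon \cX_K\to \cX$ be the inclusions.

\subsection{Purity of the intersection complex}
\label{intersection}

The perverse $t$-structure on $\cX$ is glued from the middle perversity on $\cX_s$ and the middle perversity on $\cX_K$ shifted by one \cite[\S 4]{Illusie}.
We set
\[
\IC_{\cX}:=j_{!*}(\Ql[n]).
\]

\begin{thm}
\label{gabber}
The complex $i^*\IC_{\cX}$ has weights $\leq n$, and the complex $i^!\IC_{\cX}$ has weights $\geq n$.
\end{thm}
\begin{proof}
Consider the perverse sheaf $\cP:=R\Psi_{\cX}\Ql[d]$.
We have
\[
i^*Rj_*\Ql[n]\simeq R\Gamma(I_K,\cP)[1].
\]
The perverse cohomology of this complex consists of the invariants $\cP^{I_K}$ in degree $-1$ and the twisted coinvariants $\cP_{I_K}(-1)$ in degree $0$.
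The description of $j_{!*}$ by truncation \cite[1.4.23]{BBD} gives
\[
i^*\IC_{\cX}\simeq \cP^{I_K}[1],
\quad
i^!\IC_{\cX}\simeq \cP_{I_K}(-1)[-1].
\]
By \eqref{filtration}, we have $\ker(N)\subset M_0\cP$ and $M_{-1}\cP\subset \im(N)$.
Hence $\cP^{I_K}$ is a subobject of $M_0\cP$, and $\cP_{I_K}$ is a quotient of $\cP/M_{-1}\cP$.
By Theorem \ref{algebraic}, the first has weights $\leq d$ and the second has weights $\geq d$.
\end{proof}

\begin{cor}
\label{summand}
Let $f\colon \cY\to \cX$ be a proper morphism of flat $\cO_K$-schemes that is an isomorphism on generic fibers.
After base change to the strict henselization of $\cO_K$, the complex $\IC_{\cX}$ is a direct summand of $Rf_*\IC_{\cY}$.
\end{cor}
\begin{proof}
We indicate the base change by a bar.
Let $(\cF,\cG)$ be the pair $(\IC_{\cX},Rf_*\IC_{\cY})$ in either order.
There is a Frobenius equivariant exact sequence
\[
\Hom(\ol{\cF},\ol{\cG})
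\to
\Hom(j^*\ol{\cF},j^*\ol{\cG})
\to
\Hom(i^*\ol{\cF},i^!\ol{\cG}[1]).
\]
The functor $Rf_*$ commutes with $i^*$ and $i^!$, and it preserves upper and lower weight bounds on the special fiber.
By Theorem \ref{gabber}, $i^*\cF$ has weights $\leq n$ and $i^!\cG$ has weights $\geq n$.
Hence the third group has weights $\geq 1$ by \cite[5.1.15]{BBD}, so it has no nonzero Frobenius invariants.
It follows that the identity of $\Ql[n]$ on the generic fiber extends to morphisms
\[
\ol{\IC_{\cX}}\to \ol{Rf_*\IC_{\cY}}\to \ol{\IC_{\cX}}.
\]
Their composite is the identity because $j_{!*}$ is fully faithful.
\end{proof}

\subsection{Isolated singularities}
\label{isolated}

Throughout this subsection, $x$ is a closed point of $\cX_s$ such that $\cX-\{x\}$ is regular.
Note that this condition by itself makes $\cX_K$ smooth.
Let $\cX_{(x)}$ be the strict henselization at $x$, and let $U$ be the complement of its closed point.

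\begin{cor}
\label{link}
The group $H^a(U,\Ql)$ has weights $\leq a$ if $a<n$, and it has weights $\geq a+1$ if $a\geq n$.
\end{cor}
\begin{proof}
Let $y\neq x$ be a point of $\cX_s$ of codimension $c\geq 1$ in $\cX$.
Its closure has dimension $n-c$.
The stalk of $\Ql[n]$ at $y$ lies in degree $-n<c-n$.
By absolute purity \cite{Fujiwara}, its costalk lies in degree $2c-n>c-n$.
Hence $\IC_{\cX}$ restricts to $\Ql[n]$ on $\cX-\{x\}$, and it is the intermediate extension of this restriction.
Its stalk and costalk at $x$ are therefore
\[
\tau_{\leq -1}\big(R\Gamma(U,\Ql)[n]\big)
\quad\text{and}\quad
\tau_{\geq 0}\big(R\Gamma(U,\Ql)[n]\big)[-1].
\]
By Theorem \ref{gabber}, these have weights $\leq n$ and $\geq n$ respectively, which is the claim.
\end{proof}

Over the complex numbers, the next result is due to Mumford \cite{Mumford} for surfaces and to Goresky and MacPherson \cite{GM} in general.

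\begin{cor}
Let $f\colon \cY\to \cX$ be a proper morphism that is an isomorphism over $\cX-\{x\}$, where $\cY$ is regular and flat over $\cO_K$.
Let $E$ be the geometric fiber over $x$, and set $\cY':=\cY\times_{\cX}\cX_{(x)}$.
Then $H^a(E,\Ql)$ is pure of weight $a$ for $a\geq n$, and the intersection form
\[
H^n(E,\Ql)^\vee(-n)\simeq H_E^n(\cY',\Ql)\to H^n(E,\Ql)
\]
is an isomorphism.
\end{cor}
\begin{proof}
Since $\cY$ is regular, absolute purity and duality \cite[Expos\'es XVI, XVII]{ILO} give
\[
H_E^a(\cY',\Ql)\simeq H^{2n-a}(E,\Ql)^\vee(-n).
\]
As $E$ is proper, $H^a(E,\Ql)$ has weights $\leq a$ by \cite{WeilII}, so $H_E^a(\cY',\Ql)$ has weights $\geq a$.
Proper base change gives an exact sequence
\[
H_E^a(\cY',\Ql)\to H^a(E,\Ql)\to H^a(U,\Ql).
\]
For $a\geq n$, the second map vanishes by Corollary \ref{link}.
Hence the first map is surjective, and $H^a(E,\Ql)$ is pure of weight $a$.
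For $a=n$, the source and target of the first map have the same dimension, so it is an isomorphism.
\end{proof}

\end{document}
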